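\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bC{\mathbf C}
\def\bR{\mathbf R}
\def\boZ{\mathbf Z}
\def\bg{\mathbf g}
\def\bk{\mathbf k}
\def\bd{\mathbf d}
\def\cB{{\mathcal B}}
\def\cO{{\mathcal O}}
\def\chtheta{\check\theta}
\def\ox{\otimes}
\def\l{\lambda}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{A Path Rule for Symmetric Pairs and Affine Fusion Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a counting rule, free of signs, for the restriction of an irreducible
representation of a simply connected complex semisimple group to the fixed
subgroup of any involution. The rule is the same in all types. It counts
Littelmann paths whose endpoint lies in a lattice determined by the walls which
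the path touches. Together with Walton's formula, proved by Feingold and
Fredenhagen, it gives a positive rule for an affine fusion coefficient whenever
one of Walton's conditions is vacuous at a node of mark at most two. In the
classical types this covers the whole fusion matrix of a weight at all levels
above an explicit bound.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The fusion coefficients of an affine Kac-Moody algebra are non-negative
integers, but the Verlinde and Kac-Walton formulas both compute them with
cancellations. One would like to have a rule which counts something, as
Littelmann's path rule \cite{Li1,Li2} does for tensor products. This problem
goes back at least to \cite{KMSW,Wal}. In type $A$ there is a puzzle rule
\cite{BKPT}, and recently Fei \cite{Fei} has given a lattice point rule.

Feingold and Fredenhagen \cite{FF} deduced from the Frenkel-Zhu theorem
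\cite{FZ} a formula conjectured by Walton \cite{Wal}. It describes a fusion
coefficient as the dimension of a subspace of a weight space, cut out by one
condition for each node of the affine Dynkin diagram. When the condition at the
node $0$ is vacuous one gets a tensor product multiplicity \cite{PRV}, and paths
can be used. When the vacuous condition is at a node of mark two, one meets
instead the restriction of a module to a symmetric subalgebra. Every such
branching multiplicity is a fusion coefficient, so a general positive fusion
rule has to contain a positive rule for these restrictions.

Branching to symmetric subgroups is an old problem in its own right. Kostant
\cite{Kos} described the multiplicity spaces for all involutions by equations.
Counting rules are known for tensor products and Levi subgroups \cite{Li1}, for
classical pairs (see \cite{Kw,JK,ST}), and for certain quasi-split pairs by
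means of quantum symmetric pairs \cite{Wat}. As far as we know, no counting rule
valid for all symmetric pairs has been given. Our main result, Theorem
\ref{main}, is such a rule. It applies to inner and outer involutions of
classical and exceptional groups, with no restriction on the highest weights.

Theorem \ref{fusion} is the resulting rule for fusion coefficients. For
classical $\bg$ it computes all $N^{(k)\nu}_{\l,\mu}$ as soon as
$2(k+\check h)>h\la\l,\theta\ra$, however close $\mu$ and $\nu$ may be to the
affine wall. It does not solve the whole fusion problem. If none of Walton's
conditions at the nodes of mark at most two is vacuous, it gives only an upper
bound.

The proof uses several known ideas. The expansion in Demazure characters in
Lemma \ref{expansion} is the character form of a theorem of Lakshmibai,
Littelmann and Magyar \cite{LLM} and of Joseph \cite{Jo}. The way in which simple
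roots act on involutions is that of Vogan \cite{Vo} and of Richardson and
Springer \cite{RS}. Lattices were attached to orbits by Knop \cite{Kn}, and
towers of projective lines over a closed orbit were studied by Barbasch and
Evens \cite{BE} and by Brion \cite{Br}. The new step is to show that each term
of the expansion contributes $0$ or $1$ to the branching multiplicity, and to
decide which by following a lattice along the path. For this we use Teleman's
quantization theorem \cite{Te}.

The paper is arranged as follows. Section two fixes notation for semisimple Lie
algebras, Demazure operators and paths, and section three recalls Walton's
formula. In section four we define the data carried along a path. In section
five we state the two rules, work out small cases, and deduce the fusion rule
from the branching rule. In section six we refine the proof of Littelmann's rule
so that it remembers the walls. Section seven interprets our data on the flag
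variety, and section eight completes the proof.

\section{Background on Demazure Operators and Paths}

Let $\bg$ be a complex semisimple Lie algebra of rank $\ell$, and let $G$ be the
corresponding simply connected group. Let $T\subset B$ be a maximal torus and a
Borel subgroup, and let $N$ be the unipotent radical of $B$. We write
$\alpha_1,\cdots,\alpha_\ell$ for the simple roots, $\l_1,\cdots,\l_\ell$ for
the fundamental weights, $P$ for the weight lattice and $P^+$ for the set of
dominant weights. The Weyl group $W$ is generated by the simple reflections
$r_i$, and $\la x,\alpha\ra=2(x,\alpha)/(\alpha,\alpha)$. For $\l\in P^+$ let
$V^\l$ be the irreducible module with highest weight $\l$, let $V^\l_\beta$ be
its weight spaces, and let $\Pi^\l$ be its set of weights.

The Demazure operators on the group ring $\boZ[P]$ are
$$D_iF=\frac{F-e^{-\alpha_i}r_iF}{1-e^{-\alpha_i}}.$$
They satisfy $D_i^2=D_i$ and the braid relations \cite{De}. For
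$J\subseteq\{1,\cdots,\ell\}$ let $w_J$ be the longest element of the group
generated by the $r_i$, $i\in J$, and let $D_J$ be the product of the $D_i$
along a reduced word for $w_J$. Then $D_JD_i=D_J$ for $i\in J$.

For $x\in P$ let $L_x$ be the line bundle on $G/B$ whose sections are the
functions with $F(gb)=x(b)F(g)$. If $x$ is dominant then $L_x$ is generated by
its sections, which form the module $(V^x)^*$. Let $P_i\supset B$ be the minimal
parabolic subgroup attached to $\alpha_i$. Under the map $e^x\mapsto L_x$, the
operator $D_i$ corresponds in equivariant K-theory to pushing forward to $G/P_i$
and pulling back \cite{De}.

Let $\cB(\l)$ be the finite set of Lakshmibai-Seshadri paths of shape $\l$.
These are the piecewise linear maps $\pi:[0,1]\to P\ox\bR$ with $\pi(0)=0$ and
with velocities in $W\l$ which satisfy the following condition. If the velocity
changes from $\eta$ to $\eta'$ at time $t$, then there is a chain
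$\eta=\eta_0>\eta_1>\cdots>\eta_s=\eta'$ of covers in the Bruhat order on $W\l$
(in which $\l$ is least), with $\eta_j=r_{\beta_j}\eta_{j-1}$ for roots
$\beta_j$ such that $t\la\eta_{j-1},\beta_j\ra\in\boZ$.

Fix $\gamma\in P^+$ and define the heights
$$h_i^\pi(t)=\la\gamma+\pi(t),\alpha_i\ra.$$
We call $\pi$ \emph{$\gamma$-dominant} if all its heights are non-negative on
$[0,1]$. We need these results of Littelmann \cite{Li1,Li2}.
\begin{enumerate}
\item[(L1)] The character of $V^\l$ is
$ch\,V^\l=\sum_{\pi\in\cB(\l)}e^{\pi(1)}$.
\item[(L2)] The minimum $M$ of $h_i^\pi$ on $[0,1]$ is an integer.
\item[(L3)] There are mutually inverse, partially defined root operators
$\tilde e_i$, $\tilde f_i$ on $\cB(\l)$. The path $\tilde e_i\pi$ is defined
when $h_i^\pi(0)>M$. It has minimum $M+1$ and endpoint $\pi(1)+\alpha_i$, and it
agrees with $\pi$ on any initial interval on which $h_i^\pi\geq M+1$. The path
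$\tilde f_i\pi$ is defined when $h_i^\pi(1)>M$, and it agrees with $\pi$ up to
the last time at which $h_i^\pi=M$.
\end{enumerate}

If $p$ is the restriction of a path in $\cB(\l)$ to an interval $[0,u]$, put
$$F_p=\sum_{\pi\in\cB(\l),\ \pi|_{[0,u]}=p}e^{\gamma+\pi(1)}.$$

\begin{lemma}\label{tails}
Suppose that $h_i^p$ attains its minimum on $[0,u]$ at $u$, and that this
minimum is an integer $m$. Then $r_iF_p=e^{-m\alpha_i}F_p$. In particular,
$D_iF_p=F_p$ if $m=0$, and $D_iF_p=0$ if $m=-1$.
\end{lemma}

\begin{proof}
For an extension $\pi$ of $p$ with minimum $M$, put $\varepsilon=m-M$ and
$\varphi=h_i^\pi(1)-M$. These are non-negative integers by (L2). By (L3),
$\tilde e_i\pi$ is an extension of $p$ if $\varepsilon>0$, and $\tilde f_i\pi$
is an extension of $p$ if $\varphi>0$. The operator $\tilde f_i$ raises
$\varepsilon$ by one and lowers $\varphi$ by one. So the extensions of $p$ fall
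into strings on which $n=\varepsilon+\varphi$ is constant. Along a string the
endpoints decrease by $\alpha_i$, and $h_i^\pi(1)=m+\varphi-\varepsilon$ runs
through $m+n,m+n-2,\cdots,m-n$. The sum over each string therefore has the
stated symmetry.
\end{proof}

\section{Fusion Coefficients and the Walton Space}

In this section $\bg$ is simple, with highest root
$\theta=\sum_{i=1}^\ell\theta_i\alpha_i$ and $(\theta,\theta)=2$. Put
$\alpha_0=-\theta$, $\theta_0=1$ and $\chtheta_i=\theta_i(\alpha_i,\alpha_i)/2$.
The number $\theta_i$ is the \emph{mark} of the node $i$ of the affine Dynkin
diagram. The Coxeter number and the dual Coxeter number are
$$h=\sum_{i=0}^\ell\theta_i,\qquad \check h=\sum_{i=0}^\ell\chtheta_i.$$
For $0\leq i\leq\ell$ let $e_i\in\bg$ be a nonzero root vector for $\alpha_i$.

The integrable highest weight modules of level $k$ are indexed by
$$P_k^+=\{\mu\in P^+\ |\ \la\mu,\theta\ra\leq k\}.$$
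The labels of $\mu\in P_k^+$ are $m_0=k-\la\mu,\theta\ra$ and
$m_i=\la\mu,\alpha_i\ra$ for $i\geq1$, so that
$\sum_{i=0}^\ell\chtheta_im_i=k$. The fusion coefficient $N^{(k)\nu}_{\l,\mu}$
is zero unless $\nu-\mu\in\Pi^\l$. The next result is Theorem 6.2 of \cite{FF},
put into Walton's form by Lemma 3.2 of that paper.

\begin{theorem}\label{walton}\cite{FF}
Let $\l,\mu,\nu\in P_k^+$ with $\beta=\nu-\mu\in\Pi^\l$. Then
$$N^{(k)\nu}_{\l,\mu}=\dim\{v\in V^\l_\beta\ |\ e_i^{m_i+1}v=0,\
0\leq i\leq\ell\}.$$
\end{theorem}

We will also use its classical model, which holds for any semisimple Lie
algebra.

\begin{theorem}\label{prv}\cite{PRV}
Let $V$ be a finite dimensional module and let $\mu,\nu\in P^+$. The
multiplicity of $V^\nu$ in $V\ox V^\mu$ is
$$\dim\{v\in V_{\nu-\mu}\ |\ e_i^{\la\mu,\alpha_i\ra+1}v=0,\ 1\leq i\leq\ell\}.$$
\end{theorem}

In the situation of Theorem \ref{walton}, let $q_i$ be the largest integer such
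that $\beta+q_i\alpha_i\in\Pi^\l$. We call the node $i$ \emph{inactive} if
$m_i\geq q_i$. The condition at an inactive node holds for every
$v\in V^\l_\beta$. For $i\geq1$ these are the inequalities which define
Feingold's zones of stability (see \cite[Theorem 5.1]{FF}), and for $i=0$ this
is the hypothesis of \cite[Corollary 6.3]{FF}.

\begin{lemma}\label{inactive}
If $2(k+\check h)>h\la\l,\theta\ra$ then at least one node is inactive.
\end{lemma}

\begin{proof}
We have $(y,\alpha)\leq(\l,\theta)=\la\l,\theta\ra$ for every $y\in\Pi^\l$ and
every root $\alpha$. Take $y=\beta+q_i\alpha_i$ and $\alpha=\alpha_i$, multiply
by $\theta_i$, and sum over $0\leq i\leq\ell$. Since
$\sum_i\theta_i\alpha_i=0$, the result is
$$2\sum_{i=0}^\ell\chtheta_iq_i\leq h\la\l,\theta\ra.$$
If $q_i\geq m_i+1$ for all $i$, the left side is at least $2(k+\check h)$.
\end{proof}

\section{Involutions and Frames}\label{frames}

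Let $\bg$ be semisimple again. Let $\sigma$ be an automorphism of $G$ with
$\sigma^2=1$, and let $K=G^\sigma$. Then $K$ is connected and reductive, and we
may choose $T$ and $B$ to be $\sigma$-stable \cite{St}. In that case $T^\sigma$
is a maximal torus of $K$ and $B\cap K$ is a Borel subgroup of $K$. For
$\gamma\in P^+$ let $U^\gamma$ be the irreducible $K$-module whose highest
weight is the restriction of $\gamma$ to $T^\sigma$.

\begin{lemma}\label{lift}
Every irreducible $K$-module is of the form $U^\gamma$, $\gamma\in P^+$, for a
suitable $\sigma$-stable Borel subgroup containing $T$.
\end{lemma}

\begin{proof}
Let $\tau$ be an extremal weight of the module, viewed as a $\sigma$-fixed
vector in $P\ox\bR$. Regular vectors are dense among the $\sigma$-fixed ones, so
$\tau$ lies in the closure of a $\sigma$-stable Weyl chamber. Use that chamber
to define $B$. Then $\tau$ is the highest weight, and $\sigma$ permutes the
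fundamental weights. The character group $P/(1-\sigma)P$ of $T^\sigma$ has a
basis made of one fundamental weight from each orbit. The coordinates of $\tau$
in this basis are its values on the orbit sums of simple coroots, so they are
non-negative integers. Hence $\tau$ lifts to $P^+$.
\end{proof}

A \emph{frame} is a triple $\bd=(\vartheta,\Psi,\Lambda)$. Here $\vartheta$ is
an automorphism of the root system with $\vartheta^2=1$, $\Psi$ is a set of
roots fixed by $\vartheta$, and $\Lambda$ is a subgroup of $P$. The frame of
$\sigma$ is
$$\bd_\sigma=\bigl(\sigma,\ \{\alpha\ |\ \sigma=-1\hbox{ on }\bg_\alpha\},\
(1-\sigma)P\bigr).$$
A letter $i\in\{1,\cdots,\ell\}$ changes a frame $\bd$ into a frame
$\bd\cdot i$ as follows. Write $\alpha=\alpha_i$.
\begin{enumerate}
\item[(a)] If $\vartheta\alpha$ is a positive root other than $\alpha$, then
$$\bd\cdot i=(r_i\vartheta r_i,\ r_i\Psi,\ r_i\Lambda).$$
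\item[(b)] If $\alpha\in\Psi$, then
$$\bd\cdot i=(r_i\vartheta,\ \Psi',\ \Lambda+\boZ\alpha).$$
Here $\Psi'$ consists of the roots $\beta$ with $\vartheta\beta=\beta$ and
$(\beta,\alpha)=0$ for which exactly one of the following holds: $\beta\in\Psi$,
or $\alpha+\beta$ is a root.
\item[(c)] If $\vartheta\alpha=-\alpha$, then
$$\bd\cdot i=(\vartheta,\ \Psi,\ \{x\in\Lambda\ |\ \la x,\alpha\ra
\hbox{ is even}\}).$$
\item[(d)] In all other cases $\bd\cdot i=\bd$.
\end{enumerate}
A word acts on frames one letter at a time, from left to right.

Let $\pi\in\cB(\l)$ be $\gamma$-dominant. Choose $0=t_0<t_1<\cdots<t_n=1$ so
that $\pi$ is linear on each $[t_j,t_{j+1}]$, and let
$$J_j=\{i\ |\ h_i^\pi(t_j)=0\}$$
be the set of walls on which $\gamma+\pi$ lies at time $t_j$. A \emph{wall word}
of $\pi$ is obtained by writing reduced words for
$w_{J_0},w_{J_1},\cdots,w_{J_n}$ one after the other. We call $\pi$
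\emph{$(\gamma,\bd)$-admissible} if it is $\gamma$-dominant and its wall word
carries $\bd$ to a frame whose lattice contains $\gamma+\pi(1)$. For
$\bd=\bd_\sigma$ we will see that this does not depend on the choice of the wall
word.

\section{The Branching Rule and the Fusion Rule}

Here is our main result.

\begin{theorem}\label{main}
Let $\sigma$ be an automorphism of $G$ with $\sigma^2=1$ which preserves $T$ and
$B$, and let $K=G^\sigma$. For all $\l,\gamma\in P^+$, the multiplicity of
$(U^\gamma)^*$ in the restriction of $V^\l$ to $K$ is
$$\dim(V^\l\ox U^\gamma)^K=
\#\{\pi\in\cB(\l)\ |\ \pi\hbox{ is }(\gamma,\bd_\sigma)\hbox{-admissible}\}.$$
\end{theorem}

By Lemma \ref{lift} this gives all branching multiplicities from $G$ to $K$.

For the fusion rule let $\bg$ be simple, and let $a$ be a node of the affine
diagram with $\theta_a\leq2$. If $\theta_a=2$, let $\Psi_a$ be the set of roots
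in which $\alpha_a$ has odd coefficient. If $\theta_a=1$, let $\Psi_a$ be empty.
There is an element of $T$ which acts by $-1$ on the root spaces of $\Psi_a$ and
by $1$ on the others. Conjugation by it is an automorphism $\sigma_a$ with
$\sigma_a^2=1$. By the theorem of Borel and de Siebenthal, its fixed subalgebra
$\bk$ is semisimple, with simple roots $\alpha_i$ for $0\leq i\leq\ell$,
$i\neq a$.

For $\mu\in P_k^+$ let $\mu'$ be the dominant weight of $\bk$ defined by
$\la\mu',\alpha_i\ra=m_i$ for $i\neq a$. We write $\cB_\bk$ for sets of paths of
$\bk$, and $\mu'^*$ for the highest weight of the dual of the $\bk$-module with
highest weight $\mu'$.

\begin{theorem}\label{fusion}
Let $\l,\mu,\nu\in P_k^+$ with $\nu-\mu\in\Pi^\l$, and let $a$ be an inactive
node with $\theta_a\leq2$. For each $\mu'$-dominant path
$\pi'\in\cB_\bk(\nu'^*)$ choose $w\in W$ such that
$$\gamma(\pi')=w(\mu'+\pi'(1))$$
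lies in $P^+$, and put $\bd(\pi')=(1,\ w\Psi_a,\ 0)$. Then
$N^{(k)\nu}_{\l,\mu}$ is the number of pairs $(\pi',\pi)$ such that
$\pi'\in\cB_\bk(\nu'^*)$ is $\mu'$-dominant and $\pi\in\cB(\l)$ is
$(\gamma(\pi'),\bd(\pi'))$-admissible.
\end{theorem}

In the classical types all marks are $1$ or $2$, so Lemma \ref{inactive} gives
the following.

\begin{corollary}
Let $\bg$ be of type $A$, $B$, $C$ or $D$, let $\l\in P_k^+$, and suppose that
$2(k+\check h)>h\la\l,\theta\ra$. Then Theorem \ref{fusion} applies to all
$\mu,\nu\in P_k^+$ with $\nu-\mu\in\Pi^\l$.
\end{corollary}

Let us first see what Theorem \ref{main} says for $G=SL_2$ and $K=T$. Take
$\l=n\l_1$ and $\gamma=m\l_1$. The frame of $\sigma$ is $(1,\{\pm\alpha_1\},0)$.
For $0\leq j\leq n$ there is one path, whose height falls by $j$ and then rises
by $n-j$. It is $\gamma$-dominant when $j\leq m$. If $j<m$ it never touches the
wall, so the lattice remains $0$ and does not contain the endpoint. If $j=m$ the
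lattice becomes $\boZ\alpha_1$ by move (b), and the endpoint is $(n-m)\l_1$. So
the weight $-m\l_1$ occurs once in $V^\l$ if $m\leq n$ and $n-m$ is even, and
does not occur otherwise.

The moves (a), (b) and (c) all appear for $G=SL_3$ and $K=SO_3$. Here $\sigma$
exchanges the simple roots, $\Psi=\{\pm\theta\}$ and $\Lambda=\boZ(\l_1-\l_2)$.
The letters $2,1,2$ produce in turn the lattices
$$\boZ\l_2,\qquad 2\boZ\l_1+\boZ\l_2,\qquad 2P.$$
Take $\l=\theta$ and $\gamma=\l_1$. There are three $\gamma$-dominant paths.
Their wall words are $(2)$, $(2,1)$ and $(2,1,2)$, and their endpoints
$\gamma+\pi(1)$ are $2\l_1+\l_2$, $2\l_2$ and $\l_1$. Only the second is
admissible, and indeed the three dimensional module occurs once in $sl_3$.

Parity conditions like the one in (c) do occur in fusion rules. In type $D_4$
take $\l=\mu=\nu=m\theta$ and $k=2m$. The central node is inactive and
$\mu'=\nu'=0$, so the fusion coefficient is $\dim(V^\l)^\bk$. The pair
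$(\bg,\bk)$ belongs to the split real form. By the Cartan-Helgason theorem the
coefficient is therefore $1$ for even $m$ and $0$ for odd $m$.

\begin{proof}[Proof of Theorem \ref{fusion} from Theorem \ref{main}]
Put $\beta=\nu-\mu$, so that also $\nu'-\mu'=\beta$. In this proof write
$E^\tau$ for the irreducible $\bk$-module with extremal weight $\tau$. Since $a$
is inactive, Theorem \ref{walton} and then Theorem \ref{prv} for $\bk$ give
\begin{align}
N^{(k)\nu}_{\l,\mu}&=\dim\{v\in V^\l_\beta\ |\ e_i^{m_i+1}v=0,\ i\neq a\}
\notag\\
&=\dim(V^\l\ox E^{\mu'}\ox E^{\nu'^*})^\bk.\label{tobranching}
\end{align}
By Littelmann's rule \cite{Li1}, $E^{\mu'}\ox E^{\nu'^*}$ is the sum of the
modules $E^\tau$ with $\tau=\mu'+\pi'(1)$, over the $\mu'$-dominant paths
$\pi'\in\cB_\bk(\nu'^*)$. Each such $\tau$ differs from $-\beta$ by a sum of
roots, so it lies in $P$.

Conjugation by a representative of $w$ in $G$ replaces $\sigma_a$ by an
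automorphism $\sigma$ which is again conjugation by an element of $T$. So
$\sigma$ preserves $T$ and $B$, and its frame is $(1,w\Psi_a,0)$. The module
$E^\tau$ becomes the $G^\sigma$-module with extremal weight $w\tau$, which is
$U^{\gamma(\pi')}$. By Theorem \ref{main}, $\dim(V^\l\ox E^\tau)^\bk$ is the
number of $(\gamma(\pi'),\bd(\pi'))$-admissible paths in $\cB(\l)$.
\end{proof}

If $a$ is not inactive, the same argument shows that the number of pairs is an
upper bound for the fusion coefficient. Taking $\mu'=0$ and $m_a$ large in
(\ref{tobranching}) shows that every branching multiplicity from $\bg$ to $\bk$
is a fusion coefficient, as we said in the introduction.

\section{A refinement of the proof of the path rule}

Littelmann's rule comes from applying the Demazure operator of the longest
element of $W$ to $e^\gamma\,ch\,V^\l$ and cancelling the paths which leave the
dominant chamber. We carry out the same cancellation, but we use the operator of
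a wall only at the time when the path reaches that wall.

For a $\gamma$-dominant path $\pi$ with wall word $(i_1,\cdots,i_s)$ put
$$D_\pi=D_{i_1}\cdots D_{i_s}=D_{J_0}D_{J_1}\cdots D_{J_n}.$$
If we insert a time between $t_j$ and $t_{j+1}$, its set of walls $J$ is
contained in $J_j$, and $D_{J_j}D_J=D_{J_j}$. So $D_\pi$ does not depend on the
choice of the wall word. The following identity is due to \cite{LLM,Jo}. We
include a direct proof.

\begin{lemma}\label{expansion}
For $\l,\gamma\in P^+$ we have
$$e^\gamma\,ch\,V^\l=\sum_\pi D_\pi\bigl(e^{\gamma+\pi(1)}\bigr),$$
where the sum is over the $\gamma$-dominant paths in $\cB(\l)$.
\end{lemma}

\begin{proof}
Call an initial segment $p$ of a path dominant if its heights are non-negative.
For a set $J$ of letters, let $F_p^J$ be the part of the sum $F_p$ coming from
the paths with $h_i^\pi\geq0$ on $[0,1]$ for all $i\in J$. We claim that
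\begin{equation}\label{cancel}
D_JF_p=D_JF_p^J\qquad\hbox{for every dominant }p.
\end{equation}
Let $\pi$ contribute to $F_p-F_p^J$. By (L2) one of the heights $h_i^\pi$,
$i\in J$, reaches $-1$. Let $u$ be the first time at which this happens. It lies
beyond the domain of $p$. Every extension of $q=\pi|_{[0,u]}$ contributes to
$F_p-F_p^J$ and has the same $u$ and $q$. So $F_p-F_p^J$ is a sum of terms
$F_q$. For each of them Lemma \ref{tails} gives $D_iF_q=0$ for some $i\in J$,
and then $D_JF_q=D_JD_iF_q=0$. This proves (\ref{cancel}).

Now choose one subdivision $0=t_0<\cdots<t_n=1$ for all of $\cB(\l)$. Make it so
fine that on each interval $(t_j,t_{j+1})$ every path is linear, and every height
is either identically zero or nowhere zero. Let $p$ be a dominant segment on
$[0,t_j]$ with $j<n$, and let $J=\{i\ |\ h_i^p(t_j)=0\}$. For $i\notin J$, the
height $h_i^\pi$ of any extension of $p$ is positive at $t_j$, and so it is
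non-negative on $[t_j,t_{j+1}]$. Hence $F_p^J=\sum_{p'}F_{p'}^J$, where $p'$
runs over the dominant extensions of $p$ to $[0,t_{j+1}]$. Using Lemma
\ref{tails} with $m=0$, and then (\ref{cancel}) for $p$ and for each $p'$, we
get
$$F_p=D_JF_p=D_JF_p^J=\sum_{p'}D_JF_{p'}^J=\sum_{p'}D_JF_{p'}.$$
For $j=n$ we have $F_p=e^{\gamma+p(1)}=D_Je^{\gamma+p(1)}$. For $j=0$ we have
$F_p=e^\gamma\,ch\,V^\l$ by (L1). Iterating from $j=0$ to $j=n$ proves the
lemma.
\end{proof}

\section{Frames and covers of orbits in the flag variety}

In this section $\sigma$ is an automorphism of $G$ with $\sigma^2=1$ which
preserves $T$, but which need not preserve $B$. Let $K=G^\sigma$. The group
$B\cap\sigma(B)$ is the semidirect product of the $\sigma$-stable groups $T$ and
$N\cap\sigma(N)$. Therefore
$$K\cap B=T^\sigma\cdot(K\cap N),$$
and $K\cap N$ is connected because it is unipotent. So the closed subgroups of
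finite index in $K\cap B$ are the groups $\tilde S=S\cdot(K\cap N)$, where $S$
is closed of finite index in $T^\sigma$. We call $(\sigma,S)$ a \emph{model}.
Its frame $(\vartheta,\Psi,\Lambda)$ consists of the action of $\sigma$ on $P$,
the set of roots $\alpha$ with $\sigma=-1$ on $\bg_\alpha$, and the group of
characters of $T$ which are trivial on $S$. Since $S$ contains the identity
component of $T^\sigma$,
\begin{equation}\label{anti}
\vartheta x=-x\qquad\hbox{for all }x\in\Lambda.
\end{equation}

Let $Z$ be a smooth irreducible projective $K$-variety with an equivariant
morphism to $G/B$. Define a linear map $I_Z:\boZ[P]\to\boZ$ by
$$I_Z(e^x)=\sum_j(-1)^j\dim H^j(Z,L_x)^K,$$
where $L_x$ is pulled back to $Z$.

\begin{lemma}\label{birational}
Let $Z$ and $Z'$ be two such varieties. Suppose there is a dominant equivariant
rational map from $Z$ to $Z'$ over $G/B$ whose general fibre is a point or an
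irreducible rational curve. Then $I_Z=I_{Z'}$.
\end{lemma}

\begin{proof}
Let $Y$ be an equivariant resolution of the closure of the graph. The general
fibre of each of the morphisms $Y\to Z$ and $Y\to Z'$ is a point or a projective
line. By \cite[Theorem 7.1]{Kol}, a surjective morphism $f$ of smooth projective
varieties satisfies $f_*\cO=\cO$ and $R^jf_*\cO=0$ for $j>0$, provided that its
general fibre is connected and has $H^j(\cO)=0$ for $j>0$. The projection
formula now gives $I_Z=I_Y=I_{Z'}$.
\end{proof}

For a model $(\sigma,S)$, the variety $C=K/\tilde S$ is a finite cover of the
$K$-orbit of the base point of $G/B$. Normalize the closure of this orbit in the
function field of $C$ and resolve the singularities equivariantly. This gives a
variety $Z$ as above, with $C$ as a dense orbit. We put $I_{\sigma,S}=I_Z$. By
Lemma \ref{birational} it does not depend on the resolution. The next lemma
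explains the moves of section \ref{frames}.

\begin{lemma}\label{step}
Let $(\sigma,S)$ be a model with frame $\bd$, and let $1\leq i\leq\ell$. Then
there is a model $(\sigma',S')$ with frame $\bd\cdot i$ such that
$I_{\sigma',S'}=I_{\sigma,S}\circ D_i$.
\end{lemma}

\begin{proof}
Let $Y=Z\times_{G/P_i}G/B$, mapped to $G/B$ by the second projection. It is a
bundle of projective lines over $Z$. The geometric meaning of $D_i$ gives
$I_Y=I_Z\circ D_i$. The part of $Y$ over $C$ is $K\times_{\tilde S}(P_i/B)$.

Let $R$ be the identity component of $K\cap P_i$. It is normalized by
$\tilde S$, so $\Gamma=R\tilde S$ is a subgroup of finite index in $K\cap P_i$.
The map
$$K\times_{\tilde S}(P_i/B)\longrightarrow K\times_\Gamma(P_i/B)$$
has fibre $\Gamma/\tilde S$. This fibre is homogeneous under the connected
linear group $R$ and has dimension at most one, so it is a point or an
irreducible rational curve.

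In each case we will find $g\in P_i$ such that the $R$-orbit of $gB$ is dense in
$P_i/B$, and such that $\sigma'=Ad(g)^{-1}\circ\sigma\circ Ad(g)$ preserves $T$.
Then $K/(\Gamma\cap gBg^{-1})$ is dense and open in $K\times_\Gamma(P_i/B)$. The
group $g^{-1}\Gamma g\cap B$ has finite index in $G^{\sigma'}\cap B$. Its image
$S'$ in $T=B/N$ therefore defines a model $(\sigma',S')$. After translating by
$g^{-1}$, Lemma \ref{birational} gives $I_Y=I_{\sigma',S'}$. It remains to
choose $g$ and to compute the frame of $(\sigma',S')$.

Write $\alpha=\alpha_i$. Let $e\in\bg_\alpha$ and $f\in\bg_{-\alpha}$ be standard
generators of the corresponding subalgebra $sl_2$, and let
$\check\alpha:\bC^*\to T$ be the coroot. The Lie algebra of $R$ is spanned by
that of $T^\sigma$ and by the vectors $y+\sigma y$, $y\in\bg_\beta$, for which
$\beta$ and $\vartheta\beta$ are both roots of $P_i$. In cases (a) and (b) it is
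equal to the Lie algebra of $K\cap B$, so that $\Gamma=\tilde S$. In cases (c)
and (d) it is spanned by that Lie algebra and $f+\sigma f$. Note also that the
root spaces of the positive roots other than $\alpha$ act trivially on $P_i/B$.

(a) The vector $e+\sigma e$ lies in the Lie algebra of $K\cap N$ and acts on
$P_i/B$ as $e$ does. So we may take for $g$ a representative of $r_i$. The group
$S$ fixes $gB$, so the stabilizer of $gB$ in $\tilde S$ is the product of $S$
and a unipotent group. Hence $S'=g^{-1}Sg$, and the whole frame is transported
by $r_i$.

(b) Here $\sigma e=-e$ and $\sigma f=-f$. No element of the Lie algebra of
$K\cap N$ has a component in $\bg_\alpha$, so $K\cap N$ acts trivially on
$P_i/B$. The group $S$ contains $\check\alpha(\bC^*)$ and acts through the
character $\alpha$. Take $g=\exp(\frac{\pi}{4}(e-f))$. The point $gB$ is not
fixed by $T$, so its orbit is dense. We have $\sigma(g)=g^{-1}$, and so
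$\sigma'=Ad(g^{-2})\circ\sigma$. Since $g^{-2}$ represents $r_i$, the map
$\sigma'$ preserves $T$ and acts on $P$ by $r_i\vartheta$.

The roots fixed by $r_i\vartheta$ are the roots $\beta$ with
$\vartheta\beta=\beta$ and $(\beta,\alpha)=0$. For such a root, $\bg_\beta$ is
the zero weight space of an irreducible $sl_2$-module. That module has dimension
three if $\alpha+\beta$ is a root and dimension one if it is not, and $g^{-2}$
acts on $\bg_\beta$ by $-1$ and by $1$, respectively. This gives the set
$\Psi'$. Finally, the stabilizer of $gB$ in $\tilde S$ is
$(S\cap\ker\alpha)(K\cap N)$, and $g$ commutes with $\ker\alpha$. So
$S'=S\cap\ker\alpha$, and the new lattice is $\Lambda+\boZ\alpha$.

(c) Now $\sigma$ preserves the subgroup $SL_2$ attached to $\alpha$ and inverts
its diagonal torus. Its fixed points in this $SL_2$ form a one dimensional torus
$A$, with $A\cap B=\{1,\check\alpha(-1)\}$. We take $g=1$. The group $T^\sigma$
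normalizes $A$. The group $K\cap N$ is the intersection of $K$ with the
unipotent radical of $P_i$, so it is normal in $K\cap P_i$. Hence $A\tilde S$ is
a group. It lies in $\Gamma$ and has the same Lie algebra as $R$, so it equals
$\Gamma$. Therefore $\Gamma\cap B=(A\cap B)\tilde S$, and $S'$ is generated by
$S$ and $\check\alpha(-1)$. A character $x$ is trivial on $\check\alpha(-1)$
exactly when $\la x,\alpha\ra$ is even.

(d) Either $\sigma f=f$, or $\sigma f$ is a root vector for a positive root
other than $\alpha$. In both cases the $R$-orbit of the base point contains the
affine line $\exp(\bC f)B/B$. We take $g=1$. The orbit is an affine or a
projective line, so it is simply connected. Hence $R\cap B$ is connected and
lies in $\tilde S$. Then $\Gamma\cap B=(R\cap B)\tilde S=\tilde S$, and the
model is unchanged.
\end{proof}

\section{Conclusion of the proof}

We still have to evaluate $I_{\sigma,S}$ on dominant weights. We recall what we
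need from geometric invariant theory.

Let a connected reductive group $K$ act on a smooth projective variety $Z$ with
an ample equivariant line bundle $M$. Fix a maximal torus $T_K$ and a Weyl group
invariant inner product, which identifies characters and cocharacters over
$\bR$. The complement of the semistable set $Z^{ss}$ is a finite union of
Kirwan-Ness strata \cite{Ki}. Each stratum has a one parameter subgroup $b$ of
$T_K$ and a set $Z_b$ of $b$-fixed points, its centre. For $z\in Z_b$, consider
the weights of $M$ at the $T_K$-fixed points in the closure of $T_Kz$. The point
of their convex hull nearest to the origin is a nonzero multiple of $b$.

\begin{theorem}\label{teleman}\cite[\S2]{Te}
Let $L$ be an equivariant line bundle on $Z$. Suppose that, for every unstable
stratum and every $z\in Z_b$, the weight of $b$ on $L_z$ is zero or has the same
sign as its weight on $M_z$. Then $H^j(Z,L)^K\cong H^j(Z^{ss},L)^K$ for all $j$.
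\end{theorem}

\begin{lemma}\label{vanishing}
If $K$ has a dense orbit in $Z$ and the equivariant line bundle $L$ is generated
by its sections, then $H^j(Z,L)^K=0$ for $j>0$.
\end{lemma}

\begin{proof}
Fix an ample equivariant line bundle $M_0$, and put $M=L^m\ox M_0$, which is
ample for $m\geq0$. We check the hypothesis of Theorem \ref{teleman} for large
$m$. Let $z\in Z_b$, and let $(\xi_1,\eta_1),\cdots,(\xi_r,\eta_r)$ be the
weights of $L$ and $M_0$ at the fixed points in the closure of $T_Kz$. This
closure is connected and is fixed pointwise by $b$. So $b$ is orthogonal to the
span of all the differences $\xi_s-\xi_t$ and $\eta_s-\eta_t$. Let $\bar\xi$ and
$\bar\eta$ be the common projections of the $\xi_s$ and of the $\eta_s$ to the
orthogonal complement of that span.

Let $y$ be the point nearest to the origin in the convex hull of the weights
$m\xi_s+\eta_s$. It is a multiple of $b$, so it equals its own projection, and
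$y=m\bar\xi+\bar\eta$. Therefore
$$(m\xi_s+\eta_s,y)=(y,y)>0,\qquad
(\xi_s,y)=m(\bar\xi,\bar\xi)+(\bar\xi,\bar\eta).$$
Only finitely many pairs of weights occur at the $T_K$-fixed points of $Z$. So
the pair $\bar\xi,\bar\eta$ belongs to a finite set which does not depend on
$m$. It follows that, for $m$ large, $(\xi_s,y)\geq0$ for all strata and all
$z$. This is the required condition on signs.

Since $K$ has a dense orbit, the quotient of $Z^{ss}$ by $K$ is a point or is
empty. The quotient map is affine, so $Z^{ss}$ is affine, and $L$ has no higher
cohomology on it.
\end{proof}

\begin{lemma}\label{value}
Let $(\sigma,S)$ be a model with frame $(\vartheta,\Psi,\Lambda)$, and let
$x\in P^+$. Then $I_{\sigma,S}(e^x)$ is $1$ if $x\in\Lambda$, and is $0$
otherwise.
\end{lemma}

\begin{proof}
By Lemma \ref{vanishing}, $I_{\sigma,S}(e^x)=\dim H^0(Z,L_x)^K$. An invariant
section is determined by its restriction to the dense orbit $C=K/\tilde S$. The
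space of invariant sections over $C$ is one dimensional if $x$ is trivial on
$S$, that is, if $x\in\Lambda$, and it is zero otherwise. So let $x\in\Lambda$,
and let $s$ be a nonzero invariant section over $C$. We must show that $s$ has
no poles on $Z$.

By (\ref{anti}) we have $\vartheta x=-x$. The twist of $V^x$ by $\sigma$ then
has $-x$ as an extremal weight, so it is dual to $V^x$. Hence $V^x$ has a
nondegenerate bilinear form with
$$[gv,\sigma(g)v']=[v,v']\qquad\hbox{for all }g\in G.$$
Weight vectors of weights $y$ and $y'$ are orthogonal for this form unless
$y+\vartheta y'=0$. So a highest weight vector $v_x$ is orthogonal to all the
other weight spaces, and $[v_x,v_x]\neq0$. The function $g\mapsto[gv_x,gv_x]$ is
thus a $K$-invariant section of $L_{2x}$ on all of $G/B$ which does not vanish
at the base point. Its pullback to $C$ is a nonzero multiple of $s^2$. So $s^2$
is regular on $Z$. Since $Z$ is smooth, $s$ is regular as well.
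\end{proof}

We now return to the situation of Theorem \ref{main}, in which $\sigma$
preserves both $T$ and $B$. The characters of $T$ which are trivial on
$T^\sigma$ form the group $(1-\sigma)P$, so the model $(\sigma,T^\sigma)$ has
frame $\bd_\sigma$. Its variety $Z=C=K/(K\cap B)$ is the flag variety of $K$.
Write $I=I_{\sigma,T^\sigma}$. The element $e^\gamma\,ch\,V^\l$ corresponds to
the bundle $L_\gamma\ox(V^\l)^*$. The Borel-Weil-Bott theorem for $K$ gives
$$I(e^\gamma\,ch\,V^\l)=\dim\bigl((U^\gamma)^*\ox(V^\l)^*\bigr)^K
=\dim(V^\l\ox U^\gamma)^K.$$
By Lemma \ref{expansion} this number is the sum of the numbers
$I(D_\pi e^{\gamma+\pi(1)})$ over the $\gamma$-dominant paths $\pi$.

Let $(i_1,\cdots,i_s)$ be a wall word of such a path. Applying Lemma \ref{step}
to each letter in turn shows that $I\circ D_\pi$ is the functional of a model
with frame $\bd_\sigma\cdot i_1\cdots i_s$. The weight $\gamma+\pi(1)$ is
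dominant. By Lemma \ref{value}, $I(D_\pi e^{\gamma+\pi(1)})$ is $1$ if this
weight lies in the lattice of that frame, and is $0$ otherwise. Since $D_\pi$
does not depend on the wall word, neither does admissibility. The sum is
therefore the number of $(\gamma,\bd_\sigma)$-admissible paths. This proves
Theorem \ref{main}, and with it Theorem \ref{fusion}.

\end{document}
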